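# The Plancherel theorem for the modular q-Toda chain beyond type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spectral decomposition of the q-Toda chain with $|q|=1$ was known only in type A. We prove it for every root system. For types B, C and D we also construct the eigenfunctions as convergent Gauss–Givental integrals, and prove that they are Weyl invariant, orthogonal and complete for the Sklyanin measure. The construction adapts the reflection-operator method of Belousov, Derkachov and Khoroshkin.

## 1. Introduction

### 1.1. The problem

Let $\Phi$ be a reduced root system spanning a Euclidean space $\mathfrak a$ of dimension $r$, with simple roots $\alpha_i$, Weyl group $W$ and Lie algebra $\mathfrak g$. Fix $b>0$. On $L^2(\mathfrak a)$ put
$$p=(2\pi i)^{-1}\nabla,\qquad X^\beta=e^{2\pi b(\beta,x)},\qquad Y^\nu=e^{2\pi b(\nu,p)} .$$
Thus $Y^\nu f(x)=f(x-ib\nu)$. These operators preserve the space $\mathcal D$ of entire functions that decay faster than every exponential, uniformly in each tube $|\operatorname{Im}x|\le\rho$.

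Etingof [E] and Sevostyanov [Se] attach to each finite-dimensional $\mathfrak g$-module $M$ a q-Toda Hamiltonian
$$H_M=\chi_M(p)+(\text{terms }X^\beta Y^\nu\text{ with }\beta>0),\qquad \chi_M(\lambda)=\sum_\nu \dim M_\nu\,e^{2\pi b(\nu,\lambda)} .$$
Our normalization is fixed in §2.2. For the vector representation in type A it is $\sum e^{2\pi bp_j}+\sum e^{2\pi b(p_{j+1}+x_{j+1}-x_j)}$.

The problem is to diagonalize the $H_M$ simultaneously in $L^2(\mathfrak a)$. It is the analogue of the Whittaker–Plancherel theorem for split real quantum groups.

### 1.2. Previous results

Kashaev [Ka] solved the rank-one case; see also [FT]. Kharchev, Lebedev and Semenov-Tian-Shansky [KLS] constructed the eigenfunctions for $\mathfrak{gl}_n$. Their orthogonality and completeness were listed as open in [HR] and proved by Schrader and Shapiro [SS2].

That theorem is the analytic input to the proof of the Frenkel–Ip conjecture on tensor products of positive representations in type A [SS1]. It plays the same role for the modular functor conjecture, which is formulated for all types in [GS].

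To my knowledge, no spectral theorem was known outside type A. For other types there are formal and polynomial eigenfunctions [FFJMM, GT, DK]. For the differential Toda chain there are Gauss–Givental formulas in the classical types [GLO] and in type BC [BDK1], with heuristic proofs of orthogonality and completeness in type BC [BDK2].

### 1.3. New results

Let $\varphi_b$ be Faddeev's quantum dilogarithm (§2.1). For a root $\alpha$ put $d_\alpha=(\alpha,\alpha)/2$, $\bar\alpha=\alpha/\sqrt{d_\alpha}$ and $b_\alpha=b\sqrt{d_\alpha}$. Write $a_i=(\bar\alpha_i,x)$ and $\varphi_i=\varphi_{b_{\alpha_i}}$. Define unitary operators
$$G=e^{\pi i|p|^2},\qquad V=\prod_i\varphi_i(a_i),\qquad \tau=GV .$$
As in type A, we call $\tau$ the Dehn twist. Let $C=\{\lambda:(\alpha_i,\lambda)<0\text{ for all }i\}$, and let $\check h(x)=\int h(\lambda)e^{2\pi i(\lambda,x)}d\lambda$.

**Theorem A (all types).** *For every $\Phi$ and every $b>0$:*

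1. *The limit $\Omega h=\lim_{N\to\infty}\tau^NG^{-N}\check h$ defines a unitary operator from $L^2(C)$ onto $L^2(\mathfrak a)$, and $\Omega^*\tau\Omega=e^{\pi i|\lambda|^2}$.*
2. *For $f\in\mathcal D$ we have $\Omega^*H_Mf=\chi_M\,\Omega^*f$. The operator $\Omega\chi_M\Omega^*$ is the unique self-adjoint extension of $H_M|_{\mathcal D}$ commuting with $\tau$.*
3. *The same $\Omega$ diagonalizes the Hamiltonians of the dual pair $(\Phi^\vee,b^{-1})$.*

The characters separate the points of $C$. Hence the joint spectrum is simple, with Lebesgue measure class on the Weyl chamber.

For the explicit formulas write $\varphi=\varphi_b$ and $f(s\pm y)=f(s+y)f(s-y)$. Put
$$c=c_b=\tfrac i2(b+b^{-1}),\qquad \sigma(z)=\sigma_b(z)=e^{-\pi iz^2/2}\frac{\varphi(z)}{\varphi(0)},\qquad S_u(y)=\sigma(u\pm y).$$
We treat two series together.

* **Type $B_n$.** The coordinates are $x_1,\dots,x_n$. The simple roots are $e_1$ and $e_{j+1}-e_j$. The symbols $x_0,y_0$ denote the constant $ib/4$. Put $s_\lambda=\sigma(\lambda)\sigma(\lambda-ib/2)$ and $\Psi^{(0)}=1$.
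* **Type $D_{n+1}$.** The coordinates are $x_0,\dots,x_n$. The simple roots are $e_1\pm e_0$ and $e_{j+1}-e_j$ for $j\ge1$. Put $s_\lambda=S_\lambda(x_0-y_0)$ and $\Psi^{(0)}=e^{2\pi i\lambda_0x_0}$.

For a scalar $\lambda$ let $v_\pm=(c\pm\lambda)/2$, and define
$$\begin{aligned}\Lambda^{(n)}_\lambda(x,z,y)={}&s_\lambda\,e^{2\pi i\lambda\left(2\sum_1^nz_j-\sum_1^nx_j-\sum_1^{n-1}y_j\right)}\,\frac{\varphi(z_1+v_-\pm y_0)}{\varphi(z_1-v_-\pm x_0)}\\&\times\prod_{j=1}^n\frac1{\varphi(x_j-z_j-v_+)}\prod_{j=1}^{n-1}\frac{\varphi(y_j-z_j+v_+)\,\varphi(z_{j+1}-y_j+v_-)}{\varphi(z_{j+1}-x_j-v_-)} .\end{aligned}$$
Here $z\in\mathbb R^n$, and $y$ has one coordinate fewer than $x$. Set
$$\Psi^{(n)}_{\lambda',\lambda_n}(x)=\iint\Lambda^{(n)}_{\lambda_n}(x,z,y)\,\Psi^{(n-1)}_{\lambda'}(y)\,dz\,dy .\tag{1}$$

**Theorem B (types B, C, D).** *The integrals (1) converge absolutely. The function $\Psi_\lambda(x)=\Psi^{(n)}_\lambda(x)$ is continuous and polynomially bounded in $x$, and real-analytic and $W$-invariant in $\lambda\in\mathfrak a$. The transform $\mathcal Wf(\lambda)=\int f\,\overline{\Psi_\lambda}\,dx$ extends from $\mathcal D$ to a unitary operator*
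$$L^2(\mathfrak a)\longrightarrow L^2\Big(\mathfrak a,\frac{m(\lambda)\,d\lambda}{|W|}\Big)^W,\qquad m(\lambda)=\prod_{\alpha>0}4\sinh\pi b(\alpha,\lambda)\,\sinh\pi b^{-1}(\alpha^\vee,\lambda).$$
*It takes $H_M$ to $\chi_M(\lambda)$ and $\tau$ to $e^{\pi i|\lambda|^2}$. Type $C_n$ is obtained from type $B_n$ by $b\mapsto b^{-1}$.*

I do not obtain integral formulas in the exceptional types. I also do not treat the cluster-algebraic step that the Frenkel–Ip conjecture needs in addition.

### 1.4. Method

The key idea of [BDK1] is to place a reflection operator between two rows of type A intertwiners, following Sklyanin [Sk]. Baxter operators and raising operators are then two reductions of one product. We find the reflection operators of the modular chain in §4. In §5 we obtain the raising operator as a residue of the Baxter operator and show that it computes $\Omega$.

Completeness (§3) uses monotone observables, in the spirit of Kato [K] and Lavine [L]. Antisymmetrization over $W$ removes the thresholds, and the Newton polytope of $H_M$ controls large momenta.

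## 2. Preliminaries

### 2.1. The quantum dilogarithm

For $|\operatorname{Im}z|<|c|$,
$$\log\varphi_b(z)=\frac14\int_{\mathbb R+i0}\frac{e^{-2izt}}{\sinh bt\,\sinh b^{-1}t}\,\frac{dt}t .\tag2$$
We use the following standard facts; see [FKV] and [SS2, §2].

The function $\varphi=\varphi_b=\varphi_{1/b}$ is meromorphic. Its poles are $c+ib\mathbb Z_{\ge0}+ib^{-1}\mathbb Z_{\ge0}$, and its zeros are their negatives. The pole at $c$ and the zero at $-c$ are simple. Moreover
$$\overline{\varphi(z)}\,\varphi(\bar z)=1,\qquad\sigma(z)\sigma(-z)=1,\qquad\varphi(z-\tfrac{ib}2)=(1+e^{2\pi bz})\,\varphi(z+\tfrac{ib}2).$$
Let $\kappa=\min(b,b^{-1})$. In horizontal strips, away from the zeros and poles,
$$\varphi(x+iy)=1+O(e^{3\pi\kappa x/2})\quad(x\le0),\qquad|\varphi(x+iy)|\asymp e^{-2\pi y\,x_+},\tag3$$
where $x_+=\max(x,0)$. For real $x$,
$$|\varphi(x-i\kappa/2)|^2=1+e^{2\pi\kappa x}.\tag4$$
By the maximum principle, $|\varphi(x-iy)|^{-1}\le1$ for $0\le y\le\kappa/2$.

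Write $\varphi(x)=e^{i\theta(x)}$. By (2), $\theta'''(x)=2\int e^{-2ixt}t^2(\sinh bt\sinh b^{-1}t)^{-1}dt$. This is a convolution of two positive $\operatorname{sech}^2$ functions. Since $\theta'$ and $\theta''$ vanish at $-\infty$, **$\theta'$ is positive and increasing.**

Formula (2) also gives
$$\varphi_{b/\sqrt2}(\sqrt2z)=\varphi(z\pm\tfrac{ib}4),\qquad\sigma_{b/\sqrt2}(\sqrt2z)=\sigma(z\pm\tfrac{ib}4),\qquad\sigma(2z)=\sigma(z\pm\tfrac{ib}4\pm\tfrac i{4b}).\tag5$$
For real affine forms $A,B$ in $x,p$ with $2\pi i[A,B]=1$, the pentagon identity holds:
$$\varphi(A)\varphi(B)=\varphi(B)\varphi(A+B)\varphi(A).\tag6$$

Finally put
$$E_u(k)=e^{\pi iuk}\varphi(u-k),\qquad F_u(k)=e^{\pi iuk}/\varphi(-u-k),$$
so that $E_uF_u=S_u$. For $0<\operatorname{Im}u<|c|$ these functions decay exponentially. Let $\lambda=c-u$ and $\zeta^{-1}=\varphi(0)e^{\pi ic^2/2}$. The Fourier and Ramanujan integrals of [SS2, §2.2] read
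$$\check E_u(s)=\frac{e^{-2\pi i\lambda(s+u/2)}}{\zeta\,\varphi(s-v_+)},\qquad\check F_u(s)=\zeta e^{2\pi i\lambda(s+u/2)}\varphi(v_+-s),\qquad\check S_u(s)=\sigma(c-2\lambda)S_\lambda(s).\tag7$$

### 2.2. The Hamiltonians

We use one algebraic result, from [E, Se] and [FFJMM, §§1.1, 1.2, 3]; see also [GT]. Let $\mathsf q_i=\mathsf q^{d_{\alpha_i}}$. For $\beta=\sum\beta_i\alpha_i\ge0$ let $(\mathsf q)_\beta=\prod_i(\mathsf q_i;\mathsf q_i)_{\beta_i}$. Define $J_\beta$ by $J_0=1$ and
$$J_\beta=\sum_{0\le\gamma\le\beta}\frac{\mathsf q^{(\gamma,\gamma)/2+(\ell,\gamma)}}{(\mathsf q)_{\beta-\gamma}}\,J_\gamma .$$
*For generic $\ell$, the series $\sum J_\beta\mathsf y^{\ell+\beta}$ is an eigenfunction of the difference Toda operator $H'_M$.* This operator is a finite combination of monomials $\mathsf y^\beta Y^\nu$ with $\beta\ge0$, where $Y^\nu\mathsf y^\mu=\mathsf q^{(\nu,\mu)}\mathsf y^\mu$. Its part with $\beta=0$ is $\sum\dim M_\nu Y^\nu$.

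Substitute $\mathsf q=e^{-2\pi ib^2}$ and $\mathsf y^{\alpha_i}=-\mathsf q_i^{1/2}X^{\alpha_i}$, and **define $H_M=GH'_MG^{-1}$**. We often drop the index $M$.

The recursion says that the series is also an eigenfunction of $\mathsf vG$. Here $G\mathsf y^\mu=\mathsf q^{(\mu,\mu)/2}\mathsf y^\mu$ and $\mathsf v=\sum\mathsf y^\beta/(\mathsf q)_\beta$. The commutator $[H',\mathsf vG]$ kills the series for all generic $\ell$, so it has no nonzero term of lowest degree. Hence $H'=\mathsf vH\mathsf v^{-1}$.

The series $\mathsf v$ obeys the same difference equations as $V$. For $\nu$ in the weight lattice, conjugation by either sends $Y^\nu$ to
$$\prod_iP_{i,\nu}(X^{\alpha_i})^{-\operatorname{sgn}n_i}\;Y^\nu,\qquad n_i=(\nu,\alpha_i^\vee).$$
Here $P_{i,\nu}$ is a product of $|n_i|$ factors $1+\mathsf q_i^{k/2}X^{\alpha_i}$ with $k\in\mathbb Z$.

Write $H=\sum X^\beta h_\beta(Y)$. The identity $G^{-1}HG=\mathsf vH\mathsf v^{-1}$ expresses $(\mathsf q^{-(\beta,\beta)/2}Y^{-\beta}-1)h_\beta$ through the $h_\gamma$ with $\gamma<\beta$. By induction, all exponents $\nu$ lie in the weight lattice and all coefficients are Laurent polynomials in the $\mathsf q_i^{1/2}$. So $H$ is defined for every $b$ and is entire in $b$.

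Now write $H=\sum c_\nu(X)Y^\nu$ and $H'=\sum c'_\nu(X)Y^\nu$. Let $\Sigma$ and $\Sigma'$ be their sets of exponents $(\nu,\beta)$. Since $GxG^{-1}=x+p$ and $H'=G^{-1}HG=VHV^{-1}$,
$$(\nu,\beta)\in\Sigma'\iff(\nu+\beta,\beta)\in\Sigma,\qquad c'_\nu\prod_{n_i>0}P_{i,\nu}=c_\nu\prod_{n_i<0}P_{i,\nu}.\tag8$$

**Lemma 1.** *If $c_\nu\ne0$, then $e^{2\pi b(\nu,\lambda)}\le\chi(\lambda)$ on $\mathfrak a$.*

*Proof.* Let $\mathcal N=\{\nu:c_\nu\ne0\}=\{\nu:c'_\nu\neq0\}$, and let $\nu$ be a vertex of its convex hull. By (8), a monomial $X^\gamma$ of lowest degree in $c_\nu$ also occurs in $c'_\nu$. By (8) again, $\nu\pm\gamma\in\mathcal N$. Hence $\gamma=0$, and $\nu$ is a weight of $M$. So $\mathcal N$ lies in the convex hull of the weights. ∎

## 3. Proof of Theorem A

Put $U=\tau^{-1}$ and $f_N=U^Nf$. Then $Vf_N=G^{-1}f_{N-1}$. The space $\mathcal D$ is invariant under $G^{\pm1}$.

Let $\mathcal D_\rho$ be the space of functions holomorphic near the tube $|\operatorname{Im}x|\le\rho$ that decay there faster than every exponential. Convolution with narrow Gaussians approximates any such function by elements of $\mathcal D$. The approximation holds in every exponentially weighted $L^2$ norm, on every horizontal plane of the tube.

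### 3.1. The wave operator

Let $h\in C_c^\infty(\mathfrak a)$, and let $O$ be a neighbourhood of its support. By non-stationary phase,
$$\|1_{\mathfrak a\setminus NO}(x)\,G^{-N}\check h\|=O(N^{-\infty}).\tag9$$
If $h\in C_c^\infty(C)$, then (3) gives $\|(V-1)G^{-N}\check h\|=O(N^{-\infty})$. Telescoping shows that $\Omega h$ exists and that
$$\|U^N\Omega h-G^{-N}\check h\|=O(N^{-\infty}).\tag{10}$$
By density, $\Omega$ is an isometry on $L^2(C)$, and $\tau\Omega=\Omega e^{\pi i|\lambda|^2}$.

Density and (9) also give
$$1_C(x)G^{-N}g-G^{-N}1_C(p)g\to0,\qquad(w(x)-1)G^{-N}\check h\to0.\tag{11}$$
Here $g\in L^2(\mathfrak a)$, $h\in L^2(C)$, and $w$ is any bounded function tending to $1$ as $\max_ia_i\to-\infty$.

### 3.2. Conservation of $H$

**Lemma 2.** *For $f,g\in\mathcal D$ and $N\ge0$, we have $\langle U^NHf,g\rangle=\langle U^Nf,H^\dagger g\rangle$, where $H^\dagger$ is the formal adjoint.*

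*Proof.* First let $b$ be small. Then $V^{-1}\mathcal D\subset\mathcal D_1$, and all shifts $b\nu$ in $H$ have length less than $1$. So $\mathcal D_1$ lies in the domain of the closure $\bar H$ of $H|_{\mathcal D}$, and $\bar HUf=UHf$ for $f\in\mathcal D$. Taking closures gives $U\bar H\subset\bar HU$. This proves the identity for small $b$.

Both sides are real-analytic in $b>0$. Indeed, $\varphi_b(x)^{\pm1}$ is holomorphic in $b$ near the positive axis and bounded in $x\in\mathbb R$, locally uniformly in $b$. This follows from (2) for $x\le0$, and from $\sigma(x)\sigma(-x)=1$ for $x\ge0$. So the identity holds for all $b$. ∎

Let $C_L=\{x:a_i<-L^2\text{ for all }i\}$ and
$$\eta_L(x)=L^{-r/2}\int_{C_L}e^{-\pi|x-y|^2/L}dy .$$
This function extends to an entire function bounded in tubes. On $\mathfrak a$ we have $0\le\eta_L\le1$, and $\sup_{C_{2L}}(1-\eta_L)\to0$ as $L\to\infty$.

**Lemma 3.** *There are $\varepsilon_L\to0$ such that, for all $f\in\mathcal D$ and $N\ge0$,*
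$$\|\eta_LU^Nf-\chi(p)^{-1}\eta_LU^NHf\|\le\varepsilon_L\|f\|.\tag{12}$$

*Proof.* Fix $\xi\in\mathfrak a$ and $\beta>0$. The Gaussian integral gives, uniformly in $x$,
$$\eta_L(x+i\xi)-\eta_L(x)=O(L^{-1/2}),\qquad X^\beta\eta_L(x+i\xi)=O(e^{-\delta L^2})$$
for some $\delta>0$. With Lemma 1 this yields
$$\|H^\dagger\eta_L\psi-\eta_L\chi(p)\psi\|\le\varepsilon_L\|\chi(p)\psi\|\qquad(\psi\in\mathcal D).$$
Apply Lemma 2 with $g=\eta_L\psi$. The result follows because $\chi\ge1$ and $\chi(p)\mathcal D$ is dense. ∎

### 3.3. Escape from the walls

**Lemma 4.** *For $f\in\mathcal D$ there is $\delta>0$ such that $\|e^{\delta|p|}f_N\|$ grows at most polynomially in $N$.*

*Proof.* Take $M=\mathfrak g$. Fix a small $s>0$ and put
$$m_{\nu,\beta}(f)=\|e^{2\pi s((\beta,x)+(\nu,p))}f\|^2=\int e^{4\pi s(\beta,x)}|f(x-is\nu)|^2dx .$$
Then $m_{\nu,\gamma}(G^{-1}f)=m_{\nu+\gamma,\gamma}(f)$.

Newton polytopes add under multiplication. So (8) gives
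$$\max_{\gamma:(\nu,\gamma)\in\Sigma'}(\gamma,x)=\max_{\beta:(\nu,\beta)\in\Sigma}(\beta,x)-\sum_in_i(\alpha_i,x)_+ .$$
By (3), $|V(x-is\nu)|^{-2}\asymp\exp\big(-4\pi s\sum n_i(\alpha_i,x)_+\big)$. Hence, for $(\nu,\beta)\in\Sigma$,
$$e^{4\pi s(\beta,x)}|V(x-is\nu)|^{-2}\le K\sum_{\gamma:(\nu,\gamma)\in\Sigma'}e^{4\pi s(\gamma,x)}.\tag{13}$$

*If $\beta=0$, the term $\gamma=0$ may be given coefficient $1$*, after enlarging $K$. To see this, note first that the factors of $V^{-1}$ with $n_i\ge0$ have modulus at most $1$. If $n_i<0$, setting $X^{\alpha_j}=0$ for $j\ne i$ in (8) shows that $(\nu,k_i\alpha_i)\in\Sigma'$ for some $k_i\ge1$. Where $a_i\le0$ for all these $i$, (3) bounds the left side of (13) by $1+K\sum e^{4\pi sk_i(\alpha_i,x)}$, since $s$ is small. Elsewhere some term with $\gamma\neq0$ is at least $1$, and it absorbs the term $\gamma=0$.

Therefore, for $f\in\mathcal D$ and $(\nu,\beta)\in\Sigma$,
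$$m_{\nu,\beta}(Uf)\le K_\beta\,m_{\nu,0}(f)+K\sum_{\gamma>0:\ (\nu+\gamma,\gamma)\in\Sigma}m_{\nu+\gamma,\gamma}(f),\qquad K_0=1 .$$
The first term is present only if $(\nu,0)\in\Sigma$.

We have $U\mathcal D\subset\mathcal D_\rho$ for some $\rho>0$. So, for small $s$, the operator $U$ preserves the closure of $\mathcal D$ in the norm $(\|f\|^2+\sum_\Sigma m_{\nu,\beta}(f))^{1/2}$, and the inequality can be iterated. Downward induction on the height of $\nu$ shows that every $m_{\nu,\beta}(f_N)$ grows at most polynomially. Since $(\alpha,0)\in\Sigma$ for every root $\alpha$, the lemma follows. ∎

**Lemma 5.** *For $f\in\mathcal D$ there is a sequence $N_k\to\infty$ such that*

1. *$\|1_{\mathfrak a\setminus C_L}(x)f_{N_k}\|\to0$ for each $L$;*
2. *$\lim_{R\to\infty}\limsup_k\|1_{|p|\ge R}f_{N_k}\|=0$.*

*Proof.* Choose $\xi$ with $(\bar\alpha_i,\xi)=1$ for all $i$, and put $I_N=\langle(\xi,p)f_N,f_N\rangle$. Lemma 4 and Jensen's inequality give $I_N=O(\log N)$.

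Write $\varphi_i=e^{i\theta_i}$. From $Vf_N=G^{-1}f_{N-1}$ we get
$$I_{N-1}-I_N=\frac1{2\pi}\sum_i\int\theta_i'(a_i)|f_N|^2dx .$$
These nonnegative numbers have partial sums $O(\log N)$, so they tend to $0$ along a subsequence. Since $\theta_i'$ is positive and increasing, this proves the first claim.

By the first claim, $\limsup_k\|(1-\eta_L)f_{N_k}\|\to0$ as $L\to\infty$. By (12) for $M=\mathfrak g$,
$$\|1_{|p|\ge R}\,\eta_Lf_N\|\le\varepsilon_L\|f\|+\|H_{\mathfrak g}f\|\big/\inf_{|\lambda|\ge R}\chi_{\mathfrak g}(\lambda).$$
Let $R\to\infty$ and then $L\to\infty$. ∎

### 3.4. Convergence of the antisymmetrized wave

Let $\Pi=\sum_{w\in W}\operatorname{sgn}(w)\,w$.

**Lemma 6.** *For $f\in\mathcal D$ and $R>0$, the sequence $1_{|p|<R}\,\Pi G^Nf_N$ converges in $L^2$.*

*Proof.* **Step 1: the interacting evolution.** Let $\kappa_i=\min(b_{\alpha_i},b_{\alpha_i}^{-1})$. Define $\xi_i$ by $(\bar\alpha_j,\xi_i)=\delta_{ij}\kappa_i/2$, and put $Z_i=e^{2\pi(\xi_i,p)}$.

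The function $\varphi_i^{-1}$ is bounded and holomorphic for $-\kappa_i/2\le\operatorname{Im}z\le0$. So $V^{-1}$ preserves the domain of $Z_i$, and $Z_iV^{-1}=V(x-i\xi_i)^{-1}Z_i$ there. By (4),
$$\|Z_if_{N-1}\|^2=\|Z_if_N\|^2+\|e^{\pi\kappa_ia_i}Z_if_N\|^2 .$$
Hence
$$\sum_{N\ge1}\|e^{\pi\kappa_ia_i}Z_if_N\|^2<\infty.\tag{14}$$

**Step 2: the free evolution.** Let $h\in C_c^\infty(|\lambda|<R)$ be $W$-anti-invariant, and put $\psi_N=G^{-N}\check h$. We claim that for fixed $\delta>0$ and $\xi\in\mathfrak a$,
$$\sum_N\|e^{-\delta|a_i|}\psi_N(\cdot+i\xi)\|^2\le K_R\|h\|^2 .\tag{15}$$
Use coordinates $x=(t,x')$, $\lambda=(k,k')$ and $\xi=(\xi^0,\xi')$, with first axis along $\alpha_i$. Then $h$ is odd in $k$. Up to a bounded factor, the Fourier transform in $x'$ of $\psi_N(x+i\xi)$ is
$$\int_0^Re^{-\pi iNk^2}\sin\big(2\pi k(t+i\xi^0)\big)\,h(k,k')\,dk .$$
Apply Parseval's identity for Fourier series in the variable $k^2/2$. The sum over $N$ of the squared moduli is at most
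$$K\int_0^R|\sin2\pi k(t+i\xi^0)|^2\,|h|^2\,\frac{dk}k\le K'(1+t^2)\int|h|^2dk .$$
Integrating against the weight proves (15).

**Step 3: pairing the two estimates.** Let $j(a)=\int_a^\infty e^{-\pi t^2}dt$ and $J=\prod_ij(a_i)$. Since $Vf_N=G^{-1}f_{N-1}$,
$$\langle f_N,\psi_N\rangle-\langle f_{N-1},\psi_{N-1}\rangle=\langle f_N,(1-V^{-1}J)\psi_N\rangle-\langle f_{N-1},G(1-J)\psi_N\rangle .$$
Telescoping the products gives $1-V^{-1}J=\sum_iw_i$ and $1-J=\sum_iw_i'$, where
$$w_i=\Big(1-\frac{j(a_i)}{\varphi_i(a_i)}\Big)\prod_{l<i}\frac{j(a_l)}{\varphi_l(a_l)},\qquad w_i'=(1-j(a_i))\prod_{l<i}j(a_l).$$
By (3) and the Gaussian tails of $j$, the functions
$$e^{-\pi\kappa_ia_i}w_i(x+i\xi_i)\qquad\text{and}\qquad e^{-\pi\kappa_ia_i}w'_i(x+i\xi)$$
are $O(e^{-\delta|a_i|})$, the second for any fixed $\xi$.

For each summand use
$$|\langle f_N,T\rangle|\le\|e^{\pi\kappa_ia_i}Z_if_N\|\,\|e^{-\pi\kappa_ia_i}Z_i^{-1}T\| .$$
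For the terms containing $G$, use also
$$\|e^{-\pi\kappa_ia_i}Z_i^{-1}GT\|=\|e^{-\pi\kappa_ia_i}T(\cdot+i\xi_i-i\kappa_i\bar\alpha_i/2)\| .$$
This holds on $\mathcal D$ because $G^{-1}xG=x-p$. It extends to $T=w_i'\psi_N$ by approximating with $Te^{-\epsilon(x,x)}$.

Cauchy–Schwarz and (15) now give, for $N'>N\ge1$,
$$|\langle G^{N'}f_{N'}-G^Nf_N,\check h\rangle|\le K_R\|h\|\Big(\sum_i\sum_{l\ge N}\|e^{\pi\kappa_ia_i}Z_if_l\|^2\Big)^{1/2}.$$
Take the supremum over $h$ and apply (14). ∎

### 3.5. Conclusion

Let $f\in\mathcal D$. By Lemma 6 and Lemma 5(2), the sequence $\Pi G^{N_k}f_{N_k}$ converges to some $\check g\in L^2$. By Lemma 5(1) and (11),
$$f_{N_k}=1_C(x)\Pi f_{N_k}+o(1)=1_C(x)G^{-N_k}\check g+o(1)=G^{-N_k}1_C(p)\check g+o(1).$$
Thus $f=\Omega(g|_C)$. The range of $\Omega$ is closed and contains $\mathcal D$, so $\Omega$ is unitary. This proves part 1.

Now $U^Nf-G^{-N}(\Omega^*f)^\vee\to0$ for every $f\in L^2$. Let $N\to\infty$ in (12), using (11), and then let $L\to\infty$. We get $\Omega^*f=\chi^{-1}\Omega^*Hf$ for $f\in\mathcal D$. In particular $H^\dagger=H$.

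Let $A$ be a self-adjoint extension commuting with $\tau$. Then Lemma 2 holds for all $f\in\operatorname{Dom}A$, with $Af$ in place of $Hf$. So does (12). The same limit gives $A\subset\Omega\chi\Omega^*$, and self-adjointness forces equality. This proves part 2.

Finally, $(\Phi,b)\mapsto(\Phi^\vee,b^{-1})$ fixes each $\bar\alpha$ and inverts each $b_\alpha$. So it fixes $\tau$ and $\Omega$. This proves part 3. ∎

## 4. The reflection operator

From now on the type is $B_n$ or $D_{n+1}$. Put $a_j=x_{j+1}-x_j$ for $1\le j<n$. By (5), $V=V_AV_0$, where
$$V_A=\prod_{j=1}^{n-1}\varphi(a_j),\qquad V_0=\varphi(x_1\pm x_0).$$
Let $\mathsf P=p_1+\dots+p_n$. Let $\mathsf S_u=1$ in type B and $\mathsf S_u=S_u(p_0)$ in type D. For real $u$ define the row operator, the reflection operator and the Baxter operator by
$$\begin{aligned}\mathcal B(u)&=\varphi(u-p_n)\,\varphi(a_{n-1})^{-1}\varphi(u-p_{n-1})\cdots\varphi(a_1)^{-1}\varphi(u-p_1),\\ \mathcal K(u)&=V_0^{-1}\,e^{2\pi iu\mathsf P}\,\mathsf S_u\,V_0,\\ Q(u)&=\mathcal B(u)\,\mathcal K(u)\,\mathcal B(-u)^{-1}.\end{aligned}$$

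**Lemma 7 (bulk relation; compare [SS2]).** $GV_A\mathcal B(u)=\mathcal B(u)V_AG$.

*Proof.* By (6), with products ordered by decreasing $j$,
$$\mathcal B(u)V_A=\varphi(u-p_n)\prod_{j=n-1}^1\varphi(u-p_j+a_j)\varphi(u-p_j),$$
$$V_A\mathcal B(u)=\varphi(u-p_n)\prod_{j=n-1}^1\varphi(u-p_{j+1}+a_j)\varphi(u-p_j).$$
Now use $Ga_jG^{-1}=a_j+p_{j+1}-p_j$. ∎

**Lemma 8 (reflection equation).** *Put $\mathcal T(u)=\varphi(u-p_1)^{-1}GV_0\,\varphi(u-p_1)$. Then $\mathcal T(u)\mathcal K(u)=\mathcal K(u)\mathcal T(-u)$.*

*Proof.* The factors in $p_2,\dots,p_n$ commute with everything, so we may take $n=1$. The claim is then that $Q(u)$ commutes with $\tau=GV_0$.

Write $x=x_1$, $p=p_1$, $y=x_0$ and $[A]=\varphi(A)$. In type D put $y^\pm=x_0\pm p_0$ and $\Theta=[u\pm p_0]$. In type B put $y^\pm=y$ and $\Theta=1$.

In type B it suffices to treat real constants $y$. Indeed, each paired factor $[A\pm y]^{\pm1}$ is a bounded holomorphic function of $y$ for $|\operatorname{Im}y|<|c|$, so the result continues to $y=ib/4$.

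Three applications of (6) give each of
$$\begin{aligned}V_0^{-1}[u+p]V_0&=[u+p+2x]\,[u+p+x\pm y]\,[u+p],\\ V_0[u-p]V_0^{-1}&=[u-p]\,[u-p+x\pm y]\,[u-p+2x].\end{aligned}\tag{16}$$
We also need
$$V_0\,[u+x\pm y^+]\,\Theta=\Theta\,[u+x\pm y^-]\,V_0 .\tag{17}$$
This is trivial in type B. In type D it is a form of the star-triangle relation (compare [V]). To prove it, put $A_\pm=x\pm x_0$, $B_\pm=u\pm p_0$, $C_\pm=A_\pm+B_\pm$ and $D=C_-+B_+$. Note that $D$ commutes with $A_\pm$. Each step below is one use of (6):
$$\begin{aligned}{}[A_-][A_+][C_+][C_-][B_+][B_-]&=[A_-][A_+][C_+][B_+][D][C_-][B_-]\\&=[A_-][B_+][A_+][D][C_-][B_-]\\&=[B_+][A_-+B_+][D][A_+][A_-][C_-][B_-]\\&=[B_+][A_-+B_+][D][A_+][B_-][A_-]\\&=[B_+][A_-+B_+][D][B_-][A_++B_-][A_+][A_-]\\&=[B_+][B_-][A_-+B_+][A_++B_-][A_+][A_-].\end{aligned}$$
This is (17).

By $\sigma(z)\sigma(-z)=1$, the operator $Q(u)\tau$ is a scalar multiple of
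$$Z=[u-p]\,V_0^{-1}\,\Theta\,[u+x\pm y^-]\,[u+p]\,V_0 .$$
By (16) and (17),
$$Z=[u-p]\,[u+x\pm y^+]\,[u+p+2x]\,\Theta\,[u+p+x\pm y]\,[u+p],$$
$$V_0ZV_0^{-1}=[u-p]\,[u-p+x\pm y]\,[u-p+2x]\,\Theta\,[u+x\pm y^-]\,[u+p].$$
Conjugation by $G$ sends $x\mapsto x+p$, $y\mapsto y^+$ and $y^-\mapsto y$. It takes the second line to the first. Hence $\tau Z\tau^{-1}=Z$. ∎

Distributing $e^{2\pi iu\mathsf P}$ equally between the two rows gives
$$\begin{aligned}Q(u)={}&E_u(p_n)\,\varphi(a_{n-1}-\tfrac u2)^{-1}\cdots\varphi(a_1-\tfrac u2)^{-1}E_u(p_1)\\&\times\varphi(x_1-\tfrac u2\pm x_0)^{-1}\,\mathsf S_u\,\varphi(x_1+\tfrac u2\pm x_0)\\&\times F_u(p_1)\,\varphi(a_1+\tfrac u2)\cdots\varphi(a_{n-1}+\tfrac u2)\,F_u(p_n).\end{aligned}\tag{18}$$
By (3), this defines bounded operators for $0\le\operatorname{Im}u<|c|$. They are strongly continuous in $u$ on this strip and holomorphic inside it.

**Proposition 9.** *In this strip $Q(u)=\Omega\,q_u\,\Omega^*$, where $q_u(\lambda)=\prod_jS_u(\lambda_j)$ and the product runs over all coordinates.*

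*Proof.* Let $u$ be real. The operator $V_0$ commutes with all factors of $\mathcal B(u)$ except the last. So Lemma 7 gives $\tau\mathcal B(u)=\mathcal B(u)V_A\mathcal T(u)$. Since $\mathcal K(u)$ commutes with $V_A$, Lemma 8 gives $\tau Q(u)=Q(u)\tau$.

Hence $Q(u)\Omega h=\lim\tau^NQ(u)G^{-N}\check h$. By (11), each function of $x$ in (18) may be replaced by $1$ in this limit. What remains is $q_u(p)$. The identity extends from the real line to the strip by analyticity. ∎

## 5. Proof of Theorem B

### 5.1. Convergence

Let $\Delta$ be the sum of the positive parts of the linear forms occurring in $\Lambda^{(n)}_\lambda$:
$$x_j-z_j,\quad y_j-z_j,\quad z_{j+1}-x_j,\quad z_{j+1}-y_j,\quad z_1\pm\operatorname{Re}x_0,\quad z_1\pm\operatorname{Re}y_0 .$$
The condition $\Delta=0$ says that the variables interlace. In general $|z|+|y|\le K(|x|+\Delta)$.

For real $\lambda$ we have $\operatorname{Im}v_\pm=|c|/2$. So (3) and (5) give, locally uniformly for $\lambda$ near $\mathbb R$,
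$$|\Lambda^{(n)}_\lambda(x,z,y)|\le K\exp\big(-\delta\Delta+K|\operatorname{Im}\lambda|\,|x|\big).\tag{19}$$
By induction, (1) converges absolutely, is continuous in $x$, and is holomorphic in $\lambda$ near $\mathfrak a$. For real $\lambda$ it is polynomially bounded in $x$, locally uniformly in $\lambda$.

### 5.2. Removing the last particle

Let $T_t=e^{2\pi itp_n}$. This moves a wave packet to $x_n\approx-t$. A subscript $n-1$ refers to the system without $x_n$. For $n=1$ that system is trivial in type B and free in type D.

**Lemma 10.** *Let $h=g\otimes k\in C_c^\infty(C)$, with $k$ a function of $\lambda_n$. As $t\to+\infty$,*
$$\|\Omega(e^{2\pi it\lambda_n}h)-T_t(\Omega_{n-1}g\otimes\check k)\|=O(t^{-\infty}).$$

*Proof.* Write $V=V_{n-1}V''$ and $\psi_N=(GV_{n-1})^{-N}(\Omega_{n-1}g\otimes\check k)$. By (10), $\psi_N=G^{-N}\check h+O(N^{-\infty})$. Telescoping $\tau^NT_t\psi_N$ bounds the norm in question by
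$$\sum_{N\ge1}\|(V''-1)T_t\psi_N\| .$$
Let $N_0=\lfloor t^{1/3}\rfloor$. By (9), the terms with $N\ge N_0$ contribute $O(N_0^{-\infty})$.

For the other terms we first bound the momentum. Take $u=c/2$. By (18), $e^{2\pi(\xi,p)}Q_{n-1}(u)$ is bounded for small $\xi\in\mathfrak a$. Indeed, each exponential shifts some multipliers slightly and is then absorbed by $E_u(p_j)$ or by $\mathsf S_u$. Since $q_u$ has no real zeros, Proposition 9 gives $\sup_N\|e^{\delta|p|}\psi_N\|<\infty$. For $n=1$ this bound is trivial.

Let $\vartheta\in C_c^\infty$ equal $1$ near $0$, with $0\le\vartheta\le1$. Then
$$\psi_{N-1}=G\vartheta(p/N_0)V_{n-1}\psi_N+O(N_0^{-\infty}).$$
By non-stationary phase, the convolution kernel of $G\vartheta(p/N_0)$ has $L^1$ norm $O(N_0^{-\infty})$ outside $|x|\le KN_0$. Go backwards from $N=N_0$, where (9) applies. We find that every $\psi_N$ with $N\le N_0$ has norm $O(N_0^{-\infty})$ outside $|x|\le K'N_0^2$.

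On the image of this ball under $T_t$ we have $V''-1=O(e^{-\delta t})$. This proves the lemma. ∎

### 5.3. The integral computes the wave operator

Define
$$\Gamma(\lambda)=\prod_{\alpha>0}\sigma_{b_\alpha}\big(c_{b_\alpha}-(\bar\alpha,\lambda)\big).$$
It is smooth and nonzero on $C$. For real $z$, the difference equations give
$$|\sigma(c-z)|^{-2}=\frac{\sigma(z-c)}{\sigma(z+c)}=4\sinh\pi bz\,\sinh\pi b^{-1}z .$$
Hence $|\Gamma|^{-2}=m$.

**Proposition 11.** *For $h\in C_c^\infty(C)$, we have $\int h(\lambda)\Psi_\lambda\,d\lambda=\Omega(\Gamma h)$.*

*Proof.* We use induction on $n$; the case $n=0$ is trivial. By a partition of unity and uniform approximation, it suffices to treat product functions.

Let $g\otimes k\in C_c^\infty(C)$ and $f=\Omega_{n-1}g$. By induction, $f=\int(g/\Gamma_{n-1})\Psi^{(n-1)}_{\lambda'}d\lambda'$. In particular $f$ is polynomially bounded.

In this proof $\lambda$ is a scalar and $e_\lambda=e^{2\pi i\lambda x_n}$. Write (18) as $Q(u)=\mathcal R(u)F_u(p_n)$. Put
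$$u=c-\lambda-i\epsilon,\qquad I_\epsilon=\int k(\lambda)\,\mathcal R(u)(f\otimes e_\lambda)\,d\lambda .$$
For small $\epsilon>0$, each factor of (18) is a bounded multiplier or a convolution with an exponentially decaying kernel. So $I_\epsilon$ is well defined. We compute its limit as $\epsilon\to0$ in two ways.

**By kernels.** Insert (7), and use (19) for dominated convergence. Locally uniformly in $x$,
$$I_\epsilon\to\int k(\lambda)\,\varpi(\lambda)\iint\Lambda^{(n)}_\lambda(x,z,y)f(y)\,dz\,dy\,d\lambda .\tag{20}$$
Here $\varpi(\lambda)$ equals $\zeta^{-1}e^{-\pi i\lambda(c-\lambda)}$ times $s_\lambda^{-1}$ in type B, and times $\sigma(c-2\lambda)$ in type D.

**By the spectral theorem.** Choose $k_0$ equal to $1$ on the support of $k$, with $g\otimes k_0\in C_c^\infty(C)$. For $\lambda$ in that support, $e_\lambda=\int e^{-2\pi it\lambda}T_t\check k_0\,dt$. Also $\mathcal R(u)(f\otimes e_\lambda)=F_u(\lambda)^{-1}Q(u)(f\otimes e_\lambda)$. Fubini's theorem and Proposition 9 give
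$$I_\epsilon=\int\Omega\,M_{\epsilon,t}\,\Omega^*T_t(f\otimes\check k_0)\,dt,\qquad M_{\epsilon,t}(\mu)=\int k(\lambda)e^{-2\pi it\lambda}\frac{q_u(\mu)}{F_u(\lambda)}\,d\lambda .$$
For fixed $\epsilon$, the multiplier $M_{\epsilon,t}$ decays rapidly in $t$, uniformly in $\mu$.

We have $F_u(\lambda)^{-1}=e^{-\pi iu\lambda}\varphi(i\epsilon-c)$, and $\varphi(i\epsilon-c)=O(\epsilon)$. For $0<\operatorname{Im}\lambda\le|c|/2$, the function $q_u(\mu)/F_u(\lambda)$ is holomorphic in $\lambda$. Uniformly in $\mu$, it is bounded there by
$$K\epsilon\,(\operatorname{Im}\lambda)^{-2r}e^{K|\operatorname{Re}\lambda|}.$$
Write $k=k_1e^{-\lambda^2}$. In the Fourier transform of $e^{-\lambda^2}q_u/F_u$, shift the contour to $\operatorname{Im}\lambda=|c|/(2+2t_+)$. Then convolve with the Fourier transform of $k_1$, which is a Schwartz function. This gives
$$\sup_\mu|M_{\epsilon,t}|\le K\epsilon(1+t)^{2r}\quad(t\ge0),\qquad\sup_\mu|M_{\epsilon,t}|\le K\epsilon(1+|t|)^{-2}\quad(t\le0).$$

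Now replace $\Omega^*T_t(f\otimes\check k_0)$ by $e^{2\pi it\mu_n}g\otimes k_0$. The difference is bounded in $L^2$ for all $t$, and it is $O(t^{-\infty})$ as $t\to+\infty$ by Lemma 10. So $I_\epsilon$ changes by $O(\epsilon)$ in $L^2$. Fourier inversion in $t$ then sets $\lambda=\mu_n$, and we obtain
$$I_\epsilon\to\Omega\Big((g\otimes k)\,E_{c-\mu_n}(\mu_n)\prod_{j<n}\sigma(c-\mu_n\pm\mu_j)\Big).\tag{21}$$

**Comparison.** We have $E_{c-\lambda}(\lambda)=\zeta^{-1}e^{-\pi i\lambda(c-\lambda)}\sigma(c-2\lambda)$. So $E_{c-\lambda}(\lambda)/\varpi(\lambda)=1$ in type D. In type B, by (5), this ratio is
$$s_\lambda\,\sigma(c-2\lambda)=\sigma(c-\lambda)\,\sigma(\tfrac i{2b}-\lambda)=\sigma_{b/\sqrt2}(c_{b/\sqrt2}-\sqrt2\lambda).$$
In both types the multiplier in (21) therefore equals $\varpi\,\Gamma/\Gamma_{n-1}$. Equating (20) and (21) proves the proposition for $h=(g/\Gamma_{n-1})\otimes\varpi k$. ∎

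### 5.4. Weyl invariance

**Rank one.** Consider $\mathbb R^2$ with the single root $e_2-e_1$ and $\tau=GV_A$. Theorem A applies after separating the free centre of mass. By Lemma 7, the operator
$$\varphi(a_1)^{-1}F_u(p_1)\,\varphi(a_1+\tfrac u2)\,F_u(p_2)=\big(\mathcal B(-u)V_Ae^{-\pi iu\mathsf P}\big)^{-1}$$
commutes with $\tau$. As in Proposition 9, it equals $\Omega F_u(\lambda_1)F_u(\lambda_2)\Omega^*$.

The proofs of Lemma 10 and Proposition 11 apply to this operator without change. They show that $\Omega\,F_{c-\lambda_2}(\lambda_1)$ has the kernel
$$\frac{e^{2\pi i\lambda_2x_2}}{\varphi(a_1)}\int\check F_u(x_1-y)\,\varphi(x_2-y+\tfrac u2)\,e^{2\pi i\lambda_1y}dy,\qquad u=c-\lambda_2 .$$
Put $d=\lambda_2-\lambda_1$, so that $F_u(\lambda_1)=\zeta e^{\pi i(u\lambda_1+dc-d^2/2)}\sigma(c-d)$. Substitute $y=s+(x_1+x_2-\lambda_2)/2$, and remove the centre-of-mass plane wave. The kernel of $\Omega\Gamma$ in rank one is then
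$$\psi_d(a)=\frac{e^{\pi id^2/2}}{\varphi(a)}\int e^{-2\pi ids}\,\varphi\big(\tfrac{a+c}2\pm s\big)\,ds .$$
It is real-analytic and even in $d$.

The systems $B_1$ and $D_2$ are products of rank-one systems. By Proposition 11, $\Psi^{(1)}$ equals the corresponding product of functions $\psi$ for $\lambda\in C$. By analyticity it does so for all $\lambda$. Hence $\Psi^{(1)}$ is Weyl invariant.

**Transpositions.** Let $n\ge2$, and let $\lambda,\mu$ be scalars with small positive imaginary parts. By Proposition 9, $Q(c-\lambda)$ and $Q(c-\mu)$ commute.

A prime will denote omission of the last coordinate. By (7) and (18), up to a scalar depending only on $\lambda$, the operator $Q(c-\lambda)$ has the continuous kernel
$$\int\Lambda^{(n)}_\lambda(x,z,w')\,e^{-2\pi i\lambda w_n}\,\varphi\big(w_n-z_n+\tfrac{c+\lambda}2\big)\,dz .$$
Write the kernel of $Q(c-\lambda)Q(c-\mu)$ at $(x,y)$ as an integral over $z,w,\tilde z$. Set
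$$y_{n-1}=y_n=-t,\qquad\tilde z_n=\xi-t,\qquad w_n=\omega-t,$$
and divide by $e^{2\pi i(\lambda+\mu)t}$.

Only three factors still depend on $t$. They are the dilogarithms involving $w_n-z_n$, $y_{n-1}-\tilde z_{n-1}$ and $\tilde z_n-w_{n-1}$. They are bounded and tend to $1$ as $t\to\infty$.

The remaining integrand is absolutely integrable, by (3) and (19), and it factorizes. The limit is therefore the kernel of the two-step recursion $\Lambda^{(n)}_\lambda\Lambda^{(n-1)}_\mu$, multiplied by
$$\iint e^{4\pi i\mu\xi-2\pi i(\lambda+\mu)\omega}\,\frac{\varphi(\frac{c+\mu}2-\xi)\,\varphi(\frac{c-\mu}2+\xi)}{\varphi(\omega-\xi-\frac{c+\mu}2)}\,d\xi\,d\omega .$$
Shift $\omega$ by $\xi+\mu/2$, and then $\xi$ by $\mu/2$. This factor becomes
$$e^{-2\pi i\lambda\mu}\int\frac{e^{-2\pi i(\lambda+\mu)\omega}}{\varphi(\omega-c/2)}\,d\omega\int e^{2\pi i(\mu-\lambda)\xi}\,\varphi(\tfrac c2\pm\xi)\,d\xi .$$
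It is symmetric in $\lambda,\mu$ and generically nonzero. So the two-step kernel is symmetric in $\lambda,\mu$. By (19) and continuity, this remains true for real $\lambda,\mu$.

The transpositions of $\lambda_1,\dots,\lambda_n$ and the Weyl group of $B_1$ or $D_2$ generate $W$. Hence $\Psi_\lambda$ is $W$-invariant.

### 5.5. Conclusion

By Proposition 11, $\mathcal Wf=\overline\Gamma\,\Omega^*f$ on $C$ for $f\in\mathcal D$. The function $\mathcal Wf$ is $W$-invariant, and $|\Gamma|^{-2}=m$. Unitarity and the intertwining relations now follow from Theorem A. Type C follows from Theorem A(3), since $m$ is unchanged under $(\Phi,b)\mapsto(\Phi^\vee,b^{-1})$. ∎
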